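# Exact lifespan asymptotics for critical semilinear wave equations and systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the critical curve, the lifespan of small solutions of $\Box u=|v|^p$, $\Box v=|u|^q$ is known to satisfy $T\le\exp(C/\delta)$ for positive data, where $\delta$ is a power of the size of the data. We identify the constant as the blow-up time $\sigma_*$ of a nonlocal equation on the sphere, whose initial value is determined by the radiation field. No sign or symmetry of the data is assumed. We prove the upper bound with constant $\sigma_*$ on the whole curve, for solutions that are asymptotically linear on bounded time intervals. On an explicit arc containing $p=q$, in every dimension $n\ge2$, we prove that $\delta\log T\to\sigma_*$. In particular, we obtain the exact asymptotics of $\log T$ for $\Box u=|u|^p$ at the Strauss exponent in all dimensions.

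## 1. Introduction

Let $n\ge2$ and $m=(n-1)/2$. We consider
$$\Box u=|v|^p,\qquad \Box v=|u|^q,\qquad (u,u_t,v,v_t)|_{t=0}=\varepsilon(f_1,g_1,f_2,g_2),\tag{1.1}$$
with real smooth data supported in $\{|x|\le R\}\subset\mathbb R^n$. The exponents lie on the critical curve of [DGM]:
$$1<p\le q,\qquad \frac{q+2+1/p}{pq-1}=m .$$
Put $\gamma=pq$ if $p<q$, and $\gamma=p$ if $p=q$. Put
$$\delta=\varepsilon^{p(\gamma-1)}.$$
When $p=q$, the common value is the Strauss exponent $p_0(n)$, and equal data give the single equation $\Box u=|u|^p$.

### Known results

For $n=2,3$ and suitably positive data, the lifespan satisfies $c\le\delta\log T\le C$ [AKT, KO, KT]. For $n\ge4$, Kurokawa, Takamura and Wakasa [KTW] proved $\delta\log T\le C$ for nonnegative data with $g_1,g_2\not\equiv0$. Ikeda, Sobajima and Wakasa [ISW] weakened the sign condition to $\int g_1>0$, $\int g_2>0$. Lower bounds for $n\ge4$ were studied in [GTZ] and, for radial solutions, in [K].

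For the single equation with $n\ge4$, the upper bound is due to Takamura and Wakasa [TW]; see also [ZH]. The lower bound $\delta\log T\ge c$ is due to Li and Zhou [LZ] for $n=4$, and to Lindblad and Sogge [LS] for $n\le8$ or radial data; see the survey [WY]. To my knowledge it has remained open for nonradial data when $n\ge9$.

Exact limits are known for some subcritical powers [L] and for quasilinear equations [H]. I know of no such result for the critical problem (1.1), or for the critical single equation, in any dimension.

### The limit equation

Let $u_0,v_0$ be the free waves with data $(f_1,g_1)$ and $(f_2,g_2)$. For $\omega\in\mathbb S=\mathbb S^{n-1}$ define
$$\mathcal R_1(\alpha,\omega)=\lim_{r\to\infty}(2r)^m u_0(r+\alpha,r\omega),\qquad a_1(\omega)=\int_{\mathbb R}|\mathcal R_1(\alpha,\omega)|^p\,d\alpha .$$
Define $\mathcal R_2$ and $a_2$ in the same way from $v_0$.

Write points of hyperbolic space $\mathbb H=\mathbb H^n$ as $\xi=(\cosh s,\omega\sinh s)$, with $d\xi=\sinh^{2m}\!s\,ds\,d\omega$. Put
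$$\nu=mp-m-1,\qquad c_\lambda=\frac{\Gamma(m-\lambda)}{2\pi^m\Gamma(1-\lambda)},\qquad \ell(\xi,\theta)=\cosh s-\omega\cdot\theta\,\sinh s .$$
For $A\ge0$ on $\mathbb S$, let
$$\mathcal PA(\xi)=2^{-n}c_\nu\int_{\mathbb S}\ell(\xi,\theta)^{\nu-m}A(\theta)\,d\theta,$$
$$\mathcal BA(\theta)=\begin{cases}\displaystyle c_{1/p}\int_{\mathbb H}\ell(\xi,\theta)^{1/p-m}\,(\mathcal PA(\xi))^q\,d\xi,&p<q,\\[3mm] \displaystyle 2^{-n}c_{1/p}\int_{\mathbb S}\Big(\frac{1-\theta\cdot\omega}2\Big)^{1/p-m}A(\omega)\,d\omega,&p=q.\end{cases}$$
Let $\sigma_*\in(0,\infty]$ be the maximal existence time, in $L^\infty(\mathbb S)$, of
$$\begin{aligned}&\partial_\sigma A=(\mathcal BA)^p,\quad A(0)=a_2&&(p<q),\\ &\partial_\sigma A_1=(\mathcal BA_2)^p,\quad \partial_\sigma A_2=(\mathcal BA_1)^p,\quad A_i(0)=a_i&&(p=q).\end{aligned}\tag{1.2}$$
We show in Section 2 that, for $p<q$, $\sigma_*$ is finite exactly when $(f_2,g_2)\ne0$. For $p=q$ it is finite exactly when the data are not all zero.

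### Results

A *weak solution* on $[0,T)$ is a pair $u\in L^q_{\rm loc}$, $v\in L^p_{\rm loc}$ on $[0,T)\times\mathbb R^n$, supported in $|x|\le t+R$, with
$$u=\varepsilon u_0+\Box^{-1}|v|^p,\qquad v=\varepsilon v_0+\Box^{-1}|u|^q .$$
Here $\Box^{-1}$ is the forward solution operator. The solution is *strong* if also $u,v\in L^{2(n+1)/(n-1)}_{\rm loc}$ and $|u|^{q-1},|v|^{p-1}\in L^{(n+1)/2}_{\rm loc}$.

Strong solutions are unique. This follows on short time intervals from Hölder's inequality and Strichartz's estimate $\Box^{-1}:L^{2(n+1)/(n+3)}\to L^{2(n+1)/(n-1)}$. Locally bounded solutions are strong, and so are energy solutions when $q\le\frac{n+3}{n-1}$.

**Theorem 1 (the whole critical curve).** Let $(u_\varepsilon,v_\varepsilon)$ be weak solutions on $[0,T_\varepsilon)$, where $\varepsilon\to0$ along a sequence and $T_\varepsilon\to\infty$.

(a) Suppose that
$$\int_0^M\!\!\int\big(|u_\varepsilon|^q+|v_\varepsilon|^p\big)\,dx\,dt=o(\varepsilon)\quad\text{for each fixed }M.\tag{1.3}$$
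Then $\limsup\delta\log T_\varepsilon\le\sigma_*$.

(b) Without (1.3), if $\int g_2>0$, then $\limsup\delta\log T_\varepsilon\le C$, where $C$ depends only on $n,p,R$ and the data.

Condition (1.3) says only that the nonlinear terms are negligible, compared with the data, on fixed time intervals. Part (b) recovers the critical bounds of [KTW, ISW] for smooth data, with no condition on $(f_1,g_1)$.

**Theorem 2 (exact asymptotics).** Suppose that
$$\frac{m^2}{m+1}(q-1)<1+\min\Big\{\frac1p,\frac m{m+1}\Big\}.\tag{1.4}$$
Then, for arbitrary data as above and small $\varepsilon$, (1.1) has a unique maximal strong solution, and its lifespan $T(\varepsilon)$ satisfies
$$\lim_{\varepsilon\to0}\ \varepsilon^{p(\gamma-1)}\log T(\varepsilon)=\sigma_* .$$

Condition (1.4) holds whenever $q\le\frac{n+3}{n-1}$, because then its left side is at most $\frac{2m}{m+1}$ and its right side is at least $1+\frac m{m+2}$. In particular it holds for $p=q$ in every dimension. Outside (1.4) I prove no lower bound.

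**Corollary 3.** Let $n\ge2$ and $p=p_0(n)$. For every nonzero $(f_1,g_1)\in C_c^\infty\times C_c^\infty$, the lifespan of $\Box u=|u|^p$ with data $\varepsilon(f_1,g_1)$ satisfies
$$\varepsilon^{p(p-1)}\log T(\varepsilon)\to\sigma_*\in(0,\infty).$$
For radial data, $a_1$ is constant and
$$\sigma_*=\frac1{(p-1)\,a_1^{p-1}}\left(\frac{4\,\Gamma(1-1/p)\,\Gamma(m+1/p)}{\Gamma(1/p)\,\Gamma(m-1/p)}\right)^p .$$
For example, radial solutions of $\Box u=u^2$ in four space dimensions satisfy
$$\varepsilon^2\log T(\varepsilon)\to\frac{8\pi^2}{\|f_1\|_2^2+\||\nabla|^{-1}g_1\|_2^2}.$$

**Method.** For $n\ge4$ the fundamental solution is not positive. We show that it becomes positive after a suitable average over dilations. This average is compatible with Jensen's inequality and loses nothing on the scale $\log t\sim1/\delta$, which gives Theorem 1. For Theorem 2 we follow Tataru [T] in passing to hyperbolic space and using analytic interpolation. We remove the logarithmic loss in his dispersive estimate by localizing to shells, and then perturb an approximate solution built from (1.2).

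Constants $c,C>0$ are independent of $\varepsilon$. The critical relation gives
$$q(m+\nu)=m+2+\tfrac1p,\qquad \rho:=1-q\nu=m(q-1)-1-\tfrac1p=\frac{(q-p)(q+1/p)}{pq-1}.\tag{1.5}$$
Hence $-m<\nu\le1/q\le1/p<m$. If $p<q$ then $\rho>0$. If $p=q$ then $\rho=0$ and $\nu=1/p$.

## 2. The limit equation

We use the following standard facts [H, §6.2]. A free wave with $C_c^\infty$ data is $O\big((1+t)^{-m}(1+|t-|x||)^{-m}\big)$. The limit defining $\mathcal R_i$ is locally uniform. With $\chi_+^\zeta(x)=x_+^\zeta/\Gamma(\zeta+1)$, continued analytically in $\zeta$,
$$\mathcal R_i(\alpha,\omega)=\frac1{2\pi^m}\int\big[\chi_+^{-m}(\alpha+x\cdot\omega)g_i(x)+\chi_+^{-m-1}(\alpha+x\cdot\omega)f_i(x)\big]dx .\tag{2.1}$$
The field $\mathcal R_i$ vanishes identically only if $f_i=g_i=0$. Since $mp>1$ and rotational derivatives of free waves are free waves, $a_i$ is Lipschitz.

Let $\varphi_\lambda(s)$ be the mean of $\ell(\xi,\theta)^{\lambda-m}$ over $\theta\in\mathbb S$. For $|\lambda|<m$ these spherical functions satisfy
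$$e^{-(m-\lambda)s}\le\varphi_\lambda\le C(1+s)e^{-(m-|\lambda|)s},\qquad\varphi_0\asymp(1+s)e^{-ms},\qquad(\Delta_{\mathbb H}+m^2)\varphi_0=0 .$$
The number $q(m-|\nu|)-m-1/p$ equals $2\rho$ if $\nu\ge0$, and equals $2$ if $\nu<0$. Thus $\int_{\mathbb H}\varphi_\nu^q\varphi_{1/p}\,d\xi<\infty$ when $p<q$. It follows that in both cases $\mathcal B1$ is a finite positive constant.

The map $A\mapsto(\mathcal BA)^p$ is order preserving and homogeneous of degree $\gamma$. The operator $\mathcal B$ commutes with rotations and is Lipschitz on bounded subsets of $L^\infty$. So (1.2) has a unique maximal solution, which becomes unbounded if $\sigma_*<\infty$. Comparing the solution with its rotations shows that $A$ and $\mathcal BA$ are locally Lipschitz on $[0,\sigma_*)\times\mathbb S$.

Positivity of the kernels gives the pointwise bound
$$(\mathcal BA)^p\ge c\Big(\int_{\mathbb S}A\Big)^\gamma.\tag{2.2}$$
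Therefore $\sigma_*<\infty$ unless the initial value in (1.2) is zero.

*Proof of Corollary 3 from Theorem 2.* With equal data, uniqueness gives $u=v$ and $A_1=A_2$. For constant $a_1$, equation (1.2) becomes $A'=(\mathcal B1)^pA^p$. A beta integral gives
$$\mathcal B1=\frac{\Gamma(1/p)\Gamma(m-1/p)}{4\Gamma(1-1/p)\Gamma(m+1/p)}.$$
For $n=4$ this is $1/4$, and $2\pi^2a_1=8\lim_{t\to\infty}\|u_0(t)\|_2^2=4(\|f_1\|_2^2+\||\nabla|^{-1}g_1\|_2^2)$. ∎

In the same way, if $p<q$ and $(f_2,g_2)$ is radial, then $\sigma_*^{-1}=(pq-1)(\mathcal B1)^pa_2^{pq-1}$.

We next show that the solution of (1.2) cannot be continued past $\sigma_*$, even in $L^1$.

**Lemma 4.** Take any bounded nonnegative initial value in (1.2). Let $A^0=0,A^1,A^2,\dots$ be the Picard iterates. If $\sup_i\|A^i(\sigma')\|_{L^1}<\infty$, then $\sigma'\le\sigma_*$.

*Proof.* Suppose $\sigma_*<\sigma'$. The iterates increase to an $L^1$ solution on $[0,\sigma']$, which is the bounded solution on $[0,\sigma_*)$. Call it $A$; if $p=q$, let $A$ be the sum of its two components. Then
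$$c(\mathcal BA)^p\le\partial_\sigma A\le(\mathcal BA)^p.$$

Identify $\theta$ with $(1,\theta)$, and extend functions on $\mathbb S$ to the light cone with homogeneity $-(m+\nu)$. For an orthochronous Lorentz transformation $\Lambda$ put $A^\Lambda=A\circ\Lambda$. The quantities $\ell(\xi,\theta)$ and $1-\theta\cdot\omega$ are Minkowski products. The integral over $\mathbb S$ of a function homogeneous of degree $-2m$ is Lorentz invariant. Since $p(1/p-m)=-(m+\nu)$, we obtain
$$(\mathcal BA^\Lambda)^p=((\mathcal BA)^p)^\Lambda.$$

By (2.2), the finite function $h(\sigma)=\int A^\Lambda(\sigma)$ satisfies $h'\ge c\int(\mathcal BA^\Lambda)^p\ge ch^\gamma$ on $[0,\sigma']$. Hence $h\le C(\sigma'-\sigma)^{-1/(\gamma-1)}$. Since $A^\Lambda$ increases with $\sigma$, it follows that
$$\int A^\Lambda(\sigma)+\int(\mathcal BA^\Lambda(\sigma))^p\le C\qquad\text{for all $\Lambda$ and all }\sigma<\sigma_*.\tag{2.3}$$

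Fix $\sigma<\sigma_*$ and $\theta_0\in\mathbb S$. Define $b\ge0$ by $e^{(m+\nu)b}=1+\|A(\sigma)\|_\infty$, and let $\Lambda$ be the boost with $\Lambda(1,\theta_0)=e^b(1,\theta_0)$. The time component of $\Lambda(1,\theta)$ is $\cosh b+\theta\cdot\theta_0\sinh b$. Hence $A^\Lambda\le C$ on the hemisphere $\theta\cdot\theta_0\ge0$.

We claim that $\mathcal BA^\Lambda(\theta_0)\le C$. For $p=q$ this follows from the hemisphere bound and (2.3). For $p<q$, split the integral according to the direction $\omega$ of $\xi$.

- Where $\omega\cdot\theta_0\ge1/2$, the hemisphere bound and (2.3) give $\mathcal PA^\Lambda\le C\varphi_\nu+Ce^{-(m-\nu)s}\le C\varphi_\nu$. This part is at most $C\,\mathcal B1$.
- Elsewhere, $\ell(\xi,\theta_0)\ge e^s/4\ge\ell(\xi,\theta)/4$ for every $\theta$. This part is at most $C\inf\mathcal BA^\Lambda$, which is bounded by (2.3).

Undoing the boost gives $(\mathcal BA)^p(\theta_0)\le C(1+\|A(\sigma)\|_\infty)$. By Gronwall's inequality $A$ is bounded up to $\sigma_*$, a contradiction. ∎

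## 3. Hyperbolic coordinates and a positive kernel

### The rescaled system

Translate time so that the data are posed at $t=t_0=R+1$. (A larger $t_0$ is used only for Theorem 1(b).) Extend $u,v,u_0,v_0$ by zero for $t<t_0$. Write $(t,x)=e^\tau\xi$ and
$$y=\tau-s=\log(t-|x|),\qquad z=\tau+s=\log(t+|x|).$$
All our functions vanish for $y<0$. Both $y$ and $z$ are nondecreasing along future causal curves. We use the measure
$$d\mathfrak m=e^{-2ms}d\tau\,d\xi=2^{-n}(1-e^{-2s})^{2m}\,dy\,dz\,d\omega=e^{-y-nz}\,dx\,dt .$$
For integers $0\le j\le k$, the *cell* $\Omega_{jk}=\{j\le y<j+1,\ k\le z<k+1\}$ has $\mathfrak m(\Omega_{jk})\asymp1$.

Let $D^2=-\Delta_{\mathbb H}-m^2\ge0$ and $S(b)=\sin(bD)/D$. Then $\Box=e^{-(m+2)\tau}(\partial_\tau^2+D^2)e^{m\tau}$. Define
$$\mathcal T_\lambda f=e^{mz+\lambda y}\,\Box^{-1}\big(e^{-(m+\lambda+1)z-y}f\big)=e^{(m-\lambda)s}\int_0^\infty e^{\lambda b}S(b)\big[e^{-(m+\lambda)s}f(\tau-b)\big]db .\tag{3.1}$$
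Put
$$U_0=e^{mz+\nu y}u_0,\quad V_0=e^{mz+y/p}v_0,\quad U=\varepsilon^{-\gamma/q}e^{mz+\nu y}u,\quad V=\varepsilon^{-1}e^{mz+y/p}v,$$
$$F=|V|^p,\qquad G=e^{-2\rho s}|U|^q.$$
By (1.5), the system becomes
$$V=V_0+\delta^{1/p}\mathcal T_{1/p}G,\qquad U=\begin{cases}\varepsilon^{1-p}U_0+\mathcal T_\nu F,&p<q,\\ U_0+\delta^{1/p}\mathcal T_{1/p}F,&p=q.\end{cases}\tag{3.2}$$
Moreover,
$$F\,d\mathfrak m=\varepsilon^{-p}e^{(\nu-m)z}|v|^p\,dx\,dt,\qquad\delta^{1/p}G\,d\mathfrak m=\varepsilon^{-1}e^{(1/p-m)z}|u|^q\,dx\,dt.\tag{3.3}$$

Let $Z$ denote the family consisting of $\partial_\tau$, the rotations and the Lorentz boosts. Write $w^\sharp=|w|+|Zw|$ in $t>t_0$. Since $|Zs|\le C$, the decay of free waves gives
$$U_0^\sharp\le Ce^{-(m-\nu)y},\qquad V_0^\sharp\le Ce^{-(m-1/p)y}.\tag{3.4}$$
As $z\to\infty$, $V_0$ converges locally uniformly to $V_\infty(y,\omega)=e^{y/p}\mathcal R_2(e^y-t_0,\omega)$, and $\int|V_\infty|^pdy=a_2$.

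### The kernel

For $\operatorname{Re}\zeta>-1$, let $S_\zeta(b)$ be the operator on $\mathbb H$ with kernel $\frac12(2\pi)^{-m}\chi_+^\zeta(\cosh b-\cosh d)$, where $d$ is the distance.

The Abel transform formula [Ko] states that the operator with compactly supported integrable radial kernel $f(\cosh d)$ is
$$(2\pi)^m\int_{\mathbb R}\Big(\int\chi_+^{m-1}(w-\cosh b')f(w)\,dw\Big)\cos(b'D)\,db'.$$
Therefore
$$S_\zeta(b)=\int_0^b\chi_+^{\zeta+m}(\cosh b-\cosh b')\cos(b'D)\,db'.\tag{3.5}$$
This continues $S_\zeta$ analytically to $\operatorname{Re}\zeta>-m-1$, and $S_{-m}=S$. In particular, the kernel of $S(b)$ is $O(e^{-mb})$ in the region $d\le b-1$.

Fix $0<\kappa<1-1/p$ and let
$$\phi(\tau)=\frac{\kappa^{n+2}}{(n+1)!}\tau_+^{n+1}e^{-\kappa\tau},\qquad\Phi f=\phi*f .$$
Here and below, convolution is in $\tau$ at fixed $\xi$. The function $\phi$ is a probability density. The operator $\Phi$ commutes with $\mathcal T_\lambda$, and $(1+\partial_\tau/\kappa)^{n+2}\Phi=1$. By a *mollifier* we mean a smooth probability density supported in $[0,1]$.

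Let $\overline{\mathbb H}=\mathbb H\cup\mathbb S$ be the ball compactification. We have
$$\cosh d(\xi,\xi')=\tfrac{1-\omega\cdot\omega'}2\cosh(s+s')+\tfrac{1+\omega\cdot\omega'}2\cosh(s-s').\tag{3.6}$$
Thus $\Theta=2e^{-s-s'}\cosh d$ extends to a continuous symmetric function on $\overline{\mathbb H}\times\overline{\mathbb H}$. For $\theta,\omega\in\mathbb S$, its values are $\Theta(\xi,\theta)=e^{-s}\ell(\xi,\theta)$ and $\Theta(\omega,\theta)=(1-\omega\cdot\theta)/2$.

**Lemma 5.** Let $\lambda\le1/p$, and let $\psi$ be either $\phi$ or a mollifier. For locally integrable $f$ supported in $y\ge0$,
$$\psi*\mathcal T_\lambda f(X)=\int\mathcal K(y-z',\xi,\xi')f(X')\,d\mathfrak m(X'),$$
where the kernel has the following properties.

(a) $\mathcal K(h,\xi,\xi')$ extends continuously to all pairs $\xi\ne\xi'$ in $\overline{\mathbb H}$. If $\xi$ or $\xi'$ lies in $\mathbb S$, then
$$\int\mathcal K\,dh=c_\lambda\Theta^{\lambda-m},\qquad\int|\mathcal K|\,dh\le C\Theta^{\lambda-m}.$$

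(b) If $\psi$ is a mollifier and $h+s+s'\ge2$, then $|\mathcal K|\le Ce^{-(m-\lambda)h}$.

(c) If $\psi=\phi$, then $\mathcal K\ge0$, and for $f\ge0$
$$\Phi\mathcal T_\lambda f(X)\ge c\int_{z'\le y-1}e^{-(m-\lambda)(y-z')}\,\Phi f(X')\,d\mathfrak m(X').$$

*Proof.* The operator $\int_0^\infty\psi(\tau-b)e^{\lambda b}S(b)\,db$ has kernel
$$K(\tau,d)=\frac1{2(2\pi)^m}\int_d^\infty\chi_+^{n-m}(\cosh b-\cosh d)\Big(\frac{-\partial_b}{\sinh b}\Big)^n\Big[\frac{e^{\lambda b}\psi(\tau-b)}{\sinh b}\Big]\sinh b\,db.\tag{3.7}$$
Indeed, for $\operatorname{Re}\zeta>-1$, integrating by parts $n$ times gives this formula for $S_\zeta$, with $\chi_+^{n+\zeta}$ in place of $\chi_+^{n-m}$. The integrand is $O(b^{2\operatorname{Re}\zeta})$ for small $b$. So the formula defines a holomorphic $L^1(\mathbb H)$-valued function for $\operatorname{Re}\zeta>-m-1$, and we may set $\zeta=-m$.

By (3.1), the required kernel is
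$$\mathcal K(h,\xi,\xi')=e^{(m-\lambda)(s+s')}K(h+s+s',d).$$

(a) Substitute $x=e^{b-d}$ in (3.7). As $d\to\infty$, locally uniformly in $h$,
$$e^{(m-\lambda)d}K(d+h,d)\to K_\infty(h)=\frac1{2\pi^m}\int_1^\infty\chi_+^{n-m}(x-1)(-\partial_x)^n\big[x^{\lambda-1}\psi(h-\log x)\big]dx .$$
Since $\lambda<m$, Fubini's theorem and a beta integral give $K_\infty\in L^1$ and $\int K_\infty=c_\lambda$. The boundary value of $\mathcal K$ is $\Theta^{\lambda-m}K_\infty(h-\log\Theta)$, which proves (a).

(b) For a mollifier and $\tau\ge2$, (3.7) gives
$$|K(\tau,d)|\le Ce^{(\lambda-m)\tau}1_{d\le\tau}.\tag{3.8}$$

(c) Use $1/\sinh b=2\sum_{i\ge0}e^{-(2i+1)b}$. Since $\lambda+\kappa<1$, the bracket in (3.7) is a series with positive coefficients in functions $e^{-cb}(\tau-b)_+^l$ with $c>0$. Both $-\partial_b$ and multiplication by $1/\sinh b$ preserve this form. So $K\ge0$, and keeping only the leading term gives
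$$K(\tau,d)\ge c\int_{d+1}^\infty e^{(\lambda-m)b}\phi(\tau-b)\,db .$$
Since $d\le s+s'$, (c) follows. ∎

### Limits of sources

Fix $\sigma_1>0$. Let $f=f_\varepsilon\ge0$, and let $\mathfrak n=(\mathfrak n_\sigma)_{0<\sigma<\sigma_1}$ be finite measures on $\overline{\mathbb H}$. We write $f\succeq\mathfrak n$ if
$$\liminf_{\varepsilon\to0}\int\Psi(z-z_\varepsilon,\xi)f\,d\mathfrak m\ge\iint\Psi\,dz\,d\mathfrak n_\sigma$$
whenever $\delta z_\varepsilon\to\sigma\in(0,\sigma_1)$ and $0\le\Psi\in C_c(\mathbb R\times\overline{\mathbb H})$. We write $f\rightsquigarrow\mathfrak n$ if the left-hand integrals always converge to the right side.

Only two kinds of measures occur, both without atoms:
$$[A]=2^{-n}A\,d\omega\ \text{ on }\mathbb S,\qquad\langle A\rangle=e^{-(m-1/p)s}(\mathcal PA)^q\,d\xi\ \text{ on }\mathbb H .$$
Put $\Pi_\lambda\mathfrak n(\xi)=c_\lambda\int\Theta(\xi,\xi')^{\lambda-m}d\mathfrak n(\xi')$. The definitions and (1.5) give
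$$\begin{aligned}p<q:&\quad e^{-2\rho s}(\Pi_\nu[A])^q\,d\mathfrak m=dz\,d\langle A\rangle,\qquad\Pi_{1/p}\langle A\rangle=\mathcal BA\ \text{ on }\mathbb S;\\ p=q:&\quad\Pi_{1/p}[A]=\mathcal BA\ \text{ on }\mathbb S.\end{aligned}\tag{3.9}$$

## 4. Proof of Theorem 1

Let $0<\sigma_1<\limsup\delta\log T_\varepsilon$, and pass to a subsequence with $T_\varepsilon>2e^{\sigma_1/\delta}$. We work in $z\le\sigma_1/\delta$ and set $F=G=0$ beyond it. For $0\le k\le\sigma_1/\delta-1$ put
$$I_k=\int_{k\le z<k+1}\Phi F\,d\mathfrak m,\qquad J_k=\int_{k\le z<k+1}\Phi G\,d\mathfrak m .$$

**Step 1: a crude bound.** We use the usual test function argument, as in [ISW]. In the original time variable, test (1.1) with a high power $\Psi$ of a cutoff in $t/M$ that equals $1$ for $t\le M$ and $0$ for $t\ge2M$. Put
$$X_1=M^{\nu-m}\iint|v|^p\Psi,\qquad X_2=M^{1/p-m}\iint|u|^q\Psi.$$
For $1\le M<T_\varepsilon/2$, Hölder's inequality and (1.5) give $X_1\le C+CX_2^{1/q}$ and $X_2\le C+CX_1^{1/p}$. So $X_1$ and $X_2$ are bounded. By (3.3),
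$$I_k+J_k\le C\varepsilon^{-pq}.\tag{4.1}$$

**Step 2: uniform bounds.** By Lemma 5(c), $\Phi\mathcal T_{1/p}G\ge cJ_j$ where $j+2\le y<j+3$. Jensen's inequality gives $\Phi F\ge|\Phi V|^p$, and $|\Phi V_0|\le Ce^{-cy}$. Apply $\Phi$ to the equation for $V$ and take $L^p(\mathfrak m)$ norms on $\{k\le z<k+1\}$. This yields
$$\delta\sum_{j\le k-2}J_j^p\le C(1+I_k).\tag{4.2}$$

If $p=q$, the same holds with $I$ and $J$ exchanged, and we put $H_k=I_k+J_k$. If $p<q$, put $H_k=I_k$. In that case the same argument for $U$, on the cell $\Omega_{j+2,j+2}$, gives
$$I_j\le CJ_{j+2}^{1/q}+C\varepsilon^{1-p}e^{-cj},$$
and we have $\delta\varepsilon^{(1-p)pq}\le1$. So in both cases $P_k=\delta\sum_{j\le k}H_j^\gamma$ satisfies
$$P_{k-4}\le C(1+H_k).$$

Suppose $P_k\ge M$ with $M$ large. Then $H_{k'}\ge cM$ for all $k'\ge k+4$. Hence $P$ reaches $2M$ within $5+C\delta^{-1}M^{1-\gamma}$ further steps. It reaches $2^iM$ within $5i+C'\delta^{-1}M^{1-\gamma}$ steps, as long as the indices remain in range.

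Take $i$ to be a large multiple of $\log(1/\varepsilon)$. Since $\delta i\to0$, (4.1) forces $C'M^{1-\gamma}\ge\sigma_1-\delta k-o(1)$. Thus $P_k\le C_\sigma$ for $\delta k\le\sigma<\sigma_1$ and small $\varepsilon$.

Applying this with a slightly larger $\sigma$, we find $k\ge\sigma/\delta+2$ with $H_k\le C_\sigma$. Together with (4.2) and Hölder's inequality, this gives
$$\delta\sum_{k\le\sigma/\delta}H_k\le C_\sigma,\qquad\max_{k\le\sigma/\delta}\delta^{1/p}J_k\le C_\sigma\qquad(\sigma<\sigma_1).\tag{4.3}$$

**Step 3: the region where $y$ is bounded.** Let $\delta z_\varepsilon\to\sigma\in(0,\sigma_1)$, and use the variables $(y,z-z_\varepsilon,\omega)\in\mathbb R^2\times\mathbb S$. We claim that for each $N\ge1$ there is $\Xi_N(y,\omega)\ge0$ such that, for $0\le\Psi\in C_c$,
$$\liminf\int\Psi\,\Phi^NF\,dy\,dz\,d\omega\ge\int\Psi\,\Xi_N\,dy\,dz\,d\omega,\qquad\int\Xi_N\,dy=\tilde a_2.\tag{4.4}$$
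In case (a), $\tilde a_2=a_2$. In case (b), $\tilde a_2$ is a nonzero continuous function depending only on $n,p,R$ and the data.

*Case (a).* By causality we may truncate $G$ to $z\le\sigma'/\delta$, where $\sigma<\sigma'<\sigma_1$. Let $W=\delta^{1/p}\Phi\mathcal T_{1/p}G\ge0$. Integrate $e^{-(m-1/p)s}W$ against $\varphi_0$, using (3.1) and $S(b)\varphi_0=b\varphi_0$. After division by $\tau e^{\tau/p}$ we get, for every $\tau>0$,
$$\int_{\mathbb H}\frac{1+s}\tau\,e^{-y/p}\,W(\tau,\xi)\,e^{-2ms}d\xi\le C\sum_k(1+k)e^{-k/p}\,\delta^{1/p}\!\int_{k\le z<k+1}G\,d\mathfrak m .$$
The last integral is at most $C(J_k+J_{k+1})$, so the series is dominated by (4.3). Each term tends to zero by (1.3) and (3.3). Hence the right side tends to zero.

On compact sets of our variables $s/\tau\to1$, so $W\to0$ in $L^1_{\rm loc}$. Consequently
$$V=V_0+(1+\partial_\tau/\kappa)^{n+2}W\to V_\infty$$
in distributions. Weak lower semicontinuity gives $\liminf\int\Psi F\ge\int\Psi|V_\infty|^p$. Fatou's lemma then gives (4.4) with $\Xi_N=\Phi^N|V_\infty|^p$.

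*Case (b).* By Lemma 5(c) and Jensen's inequality, $\Phi F\ge(\Phi V_0)_+^p$. So (4.4) holds with
$$\Xi_N=\Phi^{N-1}(\Phi V_\infty)_+^p,\qquad\tilde a_2=\int(\Phi V_\infty)_+^p\,dy.$$
By (2.1), with $\lambda=1/p$,
$$\int V_\infty\,dy=c_\lambda\int\big[(t_0-x\cdot\omega)^{\lambda-m}g_2+(m-\lambda)(t_0-x\cdot\omega)^{\lambda-m-1}f_2\big]dx .$$
Since $\int g_2>0$, this is positive if $t_0$ was fixed large enough. Hence $\tilde a_2\ne0$.

When $p=q$, the analogue of (4.4) holds for $G$, with $\tilde a_1=a_1$ in case (a) and $\tilde a_1=0$ in case (b).

**Step 4: iteration.** Suppose $f\succeq\mathfrak n$ with $\mathfrak n_\sigma$ atomless. Let $X_\varepsilon$ be points with $\delta y_\varepsilon\to\sigma\in(0,\sigma_1)$ and $\xi_\varepsilon\to\xi\in\overline{\mathbb H}$. If $\xi\in\mathbb S$, or if $\mathfrak n_\sigma$ is carried by $\mathbb S$, then
$$\liminf\Phi\mathcal T_\lambda f(X_\varepsilon)\ge\Pi_\lambda\mathfrak n_\sigma(\xi).\tag{4.5}$$
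To see this, take $z_\varepsilon=y_\varepsilon$. The kernels $\mathcal K(\cdot,\xi_\varepsilon,\cdot)$ are nonnegative and converge locally uniformly on $\mathbb R\times(\overline{\mathbb H}\setminus\{\xi\})$. Approximate their limit from below by functions of compact support and use Lemma 5(a).

Let $A^i$ be the Picard iterates of (1.2) with $\tilde a_1,\tilde a_2$ in place of $a_1,a_2$. First let $p<q$. We show that for each $i$ there is $N\ge1$ with $\Phi^NF\succeq[A^i]$. This is trivial for $i=0$. Assume it for $i$.

Where $\delta y$ has a positive limit, the averaged free terms are smaller than any power of $\varepsilon$. So (4.5) gives $\liminf\Phi^{N+1}U\ge\Pi_\nu[A^i(\sigma)]$ at fixed $\xi\in\mathbb H$ when $\delta z\to\sigma$. Jensen's inequality, Fatou's lemma and (3.9) yield
$$\Phi^{N+1}G\succeq\langle A^i\rangle.$$
Apply (4.5) and Jensen's inequality once more. At points with $\delta y\to\sigma'\in(0,\sigma)$, $\delta z\to\sigma$ and fixed $\omega$, we have $s\to\infty$, and
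$$\liminf\ \delta^{-1}\Phi^{N+2}F\ge(\mathcal BA^i(\sigma'))^p(\omega).$$

Now split $\int\Psi\,\Phi^{N+2}F\,d\mathfrak m$ into the parts $y\le L$ and $y>L$. Use (4.4) on the first part. On the second, use Fatou's lemma in the variables $(\delta y,z-z_\varepsilon,\omega)$. Letting $L\to\infty$, we obtain
$$\Phi^{N+2}F\succeq\Big[\tilde a_2+\int_0^\sigma(\mathcal BA^i)^p\,d\sigma'\Big]=[A^{i+1}].$$

If $p=q$, the second half of this argument shows directly that $\Phi^NG\succeq[A^i_1]$ implies $\Phi^{N+1}F\succeq[A_2^{i+1}]$. The same holds with the components exchanged.

**Step 5: conclusion.** For every $N\ge1$ and $\sigma<\sigma_1$, (4.3) gives
$$\delta\int_{z\le\sigma/\delta}\Phi^NF\,d\mathfrak m\le\delta\int_{z\le\sigma/\delta}\Phi F\,d\mathfrak m\le C_\sigma .$$
The same holds for $G$ if $p=q$. By Step 4 and Fatou's lemma, $\int_0^\sigma\|A^i\|_{L^1}d\sigma'$ is bounded uniformly in $i$.

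Each $A^i$ increases with time, so Lemma 4 applies at every $\sigma'<\sigma_1$. Hence $\sigma_1$ is at most the blow-up time of (1.2) with initial value $\tilde a$. This time equals $\sigma_*$ in case (a), and is finite in case (b). ∎

## 5. A linear estimate without logarithmic loss

Let $\|f\|_{r;jk}$ be the $L^r$ norm on $\Omega_{jk}$ with respect to $\mathfrak m/\mathfrak m(\Omega_{jk})$. Put $\|f\|_{r;k}=\sum_{j\le k}\|f\|_{r;jk}$.

**Lemma 6.** Let $0<\mu<\frac m{m+1}$ and $\frac1r=\frac{m-\mu}{2m}$, and let $r'$ be the conjugate exponent. For $f$ supported in $y\ge0$,
$$\|\mathcal T_\lambda f\|_{r;jk}\le C\sum_{k'<j}e^{-(m-\lambda)(j-k')}\|f\|_{r';k'}+C\sum_{j\le k'\le k}e^{(\mu-\lambda)(k'-j)}\|f\|_{r';k'} .$$

*Proof.* Let $\Sigma=\{l\le s\le l+2\}$ and $\Sigma'=\{l'\le s\le l'+2\}$ be shells in $\mathbb H$. All bounds below are uniform in $l,l'\ge0$. We first show that
$$\|1_\Sigma S(b)1_{\Sigma'}\|_{L^2\to L^2}\le C\qquad(b\ge0).\tag{5.1}$$
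This is clear for $b\le2$. For $b\ge2$, the bound $\|\partial_bS\|\le1$ lets us replace $S$ by its mollification in $b$. By (3.8) with $\lambda=0$, the mollified kernel is $O(e^{-mb}1_{d\le b})$.

By (3.6), the condition $d\le b$ confines $\omega'$ to a cap about $\omega$ of measure $O(e^{m(b-l-l')})$. The row and column integrals of the localized kernel are therefore $O(e^{m(l'-l)})$ and $O(e^{m(l-l')})$. Schur's test gives (5.1).

Let $\vartheta=\mu r/2\in(0,1)$. For $\operatorname{Re}\zeta=-m-\vartheta$ we claim that
$$\|1_\Sigma S_\zeta(b)1_{\Sigma'}\|_{L^2\to L^2}\le Ce^{C|\zeta|}(\sinh b)^{-\vartheta}.$$
For $b\le2$, take absolute values in (3.5). For $b>2$, do the same on $b-1\le b'\le b$. On $[0,b-1]$, write $\cos(b'D)=\partial_{b'}S(b')$, integrate by parts and use (5.1). On that interval, the supremum and the total variation of the scalar factor are $O(e^{C|\zeta|}e^{-\vartheta b})$. This proves the claim.

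For $\operatorname{Re}\zeta=0$, the kernel of $S_\zeta(b)$ is bounded by $Ce^{C|\zeta|}$. Since $2/r=m/(m+\vartheta)$, Stein's interpolation theorem at $\zeta=-m$ gives
$$\|1_\Sigma S(b)1_{\Sigma'}\|_{L^{r'}\to L^r}\le C(\sinh b)^{-\mu}.\tag{5.2}$$

Now let $f$ be supported in $\Omega_{j'k'}$. By causality we may assume $j'\le j$ and $k'\le k$. On $\Omega_{jk}$ we have $\tau=\frac{j+k}2+O(1)$ and $s=\frac{k-j}2+O(1)$. The $d\tau\,d\xi$ volume of this cell is comparable to $e^{m(k-j)}$.

Insert (5.2) in (3.1) and apply Young's inequality in $\tau$. This is allowed because $b^{-\mu}\in L^{r/2}_{\rm loc}$. Using $m/r=(m-\mu)/2$ and $m/r'=(m+\mu)/2$, we find
$$\begin{aligned}\|\mathcal T_\lambda f\|_{r;jk}&\le C\exp\Big(\tfrac{\mu-\lambda}2\big[(k-j)-(j+k-j'-k')+(k'-j')\big]\Big)\|f\|_{r';j'k'}\\&=Ce^{(\mu-\lambda)(k'-j)}\|f\|_{r';j'k'}.\end{aligned}$$

If $k'\le j-2$, then $\tau-\tau'-d\ge y-z'\ge1$, so the kernel of $S(b)$ is $O(e^{-mb})$. The same computation then applies with $(r,\mu)=(\infty,m)$. Summing over $j'$ and $k'$ proves the lemma. ∎

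## 6. Proof of Theorem 2

Fix $0<\sigma_0<\sigma_1<\sigma_*$ and let $k_0=\lfloor\sigma_0/\delta\rfloor$. We construct a solution in $\{z<k_0+1\}$.

### Exponents and norms

Choose $\mu_1$ slightly below $1/q$, and $\mu_2$ slightly below $\min\{\frac1p,\frac m{m+1}\}$, so that
$$\frac{m^2}{m+1}(q-1)<q\mu_1+\mu_2,\qquad\frac{m^2}{m+1}(p-1)<p\mu_2+\mu_1.\tag{6.1}$$
The first inequality is possible by (1.4). For the second, if $\frac1p\le\frac m{m+1}$, use $m(p-1)=1+\nu\le1+1/q$. Otherwise use $m(p-1)<1$.

By (1.5), $1/q<m/(m+1)$. If $p<q$ we take $\mu_1>\nu$. If $p=q$ we take $\mu_1=\mu_2$. Put
$$\frac1{r_i}=\frac{m-\mu_i}{2m},\qquad\varpi=1-\frac1{r_1}-\frac1{r_2}=\frac{\mu_1+\mu_2}{2m}<\frac2{n+1},$$
$$\frac1{\hat r_1}=\min\Big\{\frac1{r_1},\frac\varpi{q-1}\Big\},\qquad\frac1{\hat r_2}=\min\Big\{\frac1{r_2},\frac\varpi{p-1}\Big\}.$$
Then $\hat r_1>q$ and $\hat r_2>p$, and (6.1) gives $1/\hat r_i>1/r_i-1/(n+1)$. Hence, for some $\vartheta\in(0,1)$, the Gagliardo–Nirenberg inequality gives
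$$\|w\|_{\hat r_i;jk}\le C\|w\|_{r_i;jk}^{\vartheta}\,\big\||w|+|Zw|\big\|_{r_i;jk}^{1-\vartheta}.\tag{6.2}$$

The constant is uniform in $j,k$. Indeed, for $k-j\ge2$ the cell is $[0,1)^2\times\mathbb S$ in the variables $(y-j,z-k,\omega)$, and $Z$ controls the derivatives in these variables. The other cells are dilates of two fixed bounded domains with the cone property, on which the fields $Z$ span all directions.

Define
$$\|w\|_{X_k}=\Big(\sum_{j\le k}\|w\|_{r_2;jk}^p\Big)^{1/p},\qquad\|w\|_{Y_k}=\max_{j\le k}e^{-(\mu_1-\nu)(k-j)}\|w\|_{r_1;jk}.$$
Define $\hat X_k$ and $\hat Y_k$ in the same way, with $\hat r_2$ and $\hat r_1$. The norms $Y_k,\hat Y_k$ are used only when $p<q$. Hölder's inequality and $\rho-q(\mu_1-\nu)=1-q\mu_1>0$ give
$$\big\||V|^{p-1}w\big\|_{r_1';k}\le\|V\|_{\hat X_k}^{p-1}\|w\|_{X_k},\qquad\big\|e^{-2\rho s}|U|^{q-1}w\big\|_{r_2';k}\le C\|U\|_{\hat Y_k}^{q-1}\|w\|_{Y_k}.\tag{6.3}$$

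Let $E_k=e^{\beta\delta k}$, where $\beta\ge0$ is fixed and $\varepsilon$ is small depending on $\beta$. Let $Q=\varepsilon^{q-\gamma}$, so that $\delta^{1/p}Q=\varepsilon^{q-1}$. Lemma 6 gives the following implications, with constants independent of $\beta$:
$$\|f\|_{r_1';k}\le E_k\ \ \forall k\quad\Longrightarrow\quad\|\mathcal T_\nu f\|_{Y_k}\le CE_k\qquad(p<q),\tag{6.4}$$
$$\|f\|_{r_2';k}\le E_k+Qe^{-ck}\ \ \forall k\quad\Longrightarrow\quad\|\mathcal T_{1/p}f\|_{r_2;jk}\le C(E_j+Qe^{-c'j}).\tag{6.5}$$
For $\beta\ge1$, summing (6.5) over $j$ gives
$$\delta^{1/p}\|\mathcal T_{1/p}f\|_{X_k}\le C(\beta^{-1/p}+\varepsilon^{q-1})E_k.\tag{6.6}$$

### The nonlinear map

The unknown is $w=V-V_0$. We take $w\in W^{1,r_2}_{\rm loc}$, vanishing outside $\{t\ge t_0,\ y\ge0\}$. For $p<q$, (3.2) reads $w=\mathcal Nw$, where
$$\mathcal Uw=\mathcal T_\nu|V_0+w|^p,\qquad\mathcal Nw=\delta^{1/p}\mathcal T_{1/p}\big(e^{-2\rho s}|\varepsilon^{1-p}U_0+\mathcal Uw|^q\big).$$
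For $p=q$ the unknown is the pair $w=(U-U_0,V-V_0)$, and
$$\mathcal Nw=\delta^{1/p}\big(\mathcal T_{1/p}|V_0+w_2|^p,\ \mathcal T_{1/p}|U_0+w_1|^p\big).$$
In that case both components are measured in $X_k$, and all statements about $\mathcal U$ are omitted.

Put $\|w\|=\max_{k\le k_0}E_k^{-1}\|w\|_{X_k}$. Call $w$ *$M$-bounded* if $\|w\|_{\hat X_k}+\|\mathcal Uw\|_{\hat Y_k}\le M$ for all $k\le k_0$.

**Lemma 7.** If $w,w'$ are $M$-bounded and $\beta\ge1$, then
$$\|\mathcal Nw-\mathcal Nw'\|\le C_M(\beta^{-1/p}+\varepsilon^{q-1})\|w-w'\|,$$
$$\|(\mathcal Nw)^\sharp\|\le C_M(\beta^{-1/p}+\varepsilon^{q-1})(1+\|w^\sharp\|).$$

*Proof.* The fields $Z$ commute with $f\mapsto\int e^{\lambda b}S(b)f(\tau-b)\,db$. Hence, in distributions,
$$Z\mathcal T_\lambda f=(m-\lambda)(Zs)\mathcal T_\lambda f+\mathcal T_\lambda\big(Zf-(m+\lambda)(Zs)f\big).$$

The sources $F$ and $G$ jump at $t=t_0$. Their traces there involve only the data, and have sizes $O(1)$ and $O(Q)$ respectively. The jump contributes $e^{mz+\lambda y}$ times a free wave with data $(0,h)$, where $h$ is supported in $|x|\le R$ and has the same size.

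On $t_0<t<t_0+1$ this wave lies in $H^1\subset L^{r_i}$. Cutting it off smoothly in that strip produces a compactly supported source in $L^2\subset L^{r_i'}$. By Lemma 6, the jump therefore contributes at most $C\|h\|_\infty e^{-(m-\lambda)j}$ to each cell norm. This is within the bounds in (6.4) and (6.5).

For $p=q$ the lemma now follows from (3.4), (6.3) and (6.6).

For $p<q$, (6.3) and (6.4) give
$$\|\mathcal Uw-\mathcal Uw'\|_{Y_k}\le C_ME_k\|w-w'\|,\qquad\|(\mathcal Uw)^\sharp\|_{Y_k}\le C_ME_k(1+\|w^\sharp\|).\tag{6.7}$$
Only the $\hat X_k$ bounds were used here. By (3.4), $\|U_0^\sharp\|_{\hat Y_k}\le Ce^{-ck}$. The second inequality of (6.3) therefore bounds the $\|\cdot\|_{r_2';k}$ norms of $G-G'$ and of $G^\sharp$ by
$$C_ME_k(1+\varepsilon^{1-p}e^{-ck})^q\le C_M'(E_k+Qe^{-c'k}),$$
multiplied by $\|w-w'\|$ and by $1+\|w^\sharp\|$ respectively. Now apply (6.6). ∎

### The approximate solution

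Let $A$ solve (1.2). Put $B=\mathcal BA$ if $p<q$, and $B=(\mathcal BA_2,\mathcal BA_1)$ if $p=q$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. In $z\le\sigma_1/\delta$ define
$$\bar w=\delta^{1/p}\,\chi(s)\,\chi(y-\log t_0)\,B(\delta y,\omega).$$
Since $B$ is Lipschitz, $\bar w^\sharp\le C\delta^{1/p}$.

Let $\bar F,\bar G$ be the sources generated by $\bar w$. The estimates above with $\beta=0$, together with (6.2), give for $k\le\sigma_1/\delta-1$
$$\begin{gathered}\|\bar w^\sharp\|_{\hat X_k}+\|\bar F\|_{r_1';k}+\|(\mathcal U\bar w)^\sharp\|_{Y_k}+\|\mathcal U\bar w\|_{\hat Y_k}\le C,\\ \|\bar G\|_{r_2';k}\le C(1+Qe^{-ck}),\qquad\|(\mathcal T_{1/p}\bar G)^\sharp\|_{r_2;jk}\le C(1+Qe^{-cj}).\end{gathered}\tag{6.8}$$

**Lemma 8.** $\max_{k\le k_0}\|\mathcal N\bar w-\bar w\|_{X_k}\to0$ as $\varepsilon\to0$.

*Proof.* First let $p<q$, and let $\delta z\to\sigma\in(0,\sigma_1)$. On $y\le\delta^{-1/2}$, the $L^p_y$ norm of $\bar w$ tends to zero. On $y>\delta^{-1/2}$, the $L^p_y$ norm of $V_0$ tends to zero. Hence
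$$\int_0^z\bar F\,dy\to a_2+\int_0^\sigma B^p\,d\sigma'=A(\sigma).$$
Also $\bar F=O(\delta)$ where $s$ is bounded. Thus $\bar F\rightsquigarrow[A]$. For $p=q$ the same argument gives $\bar F\rightsquigarrow[A_2]$ and $\bar G\rightsquigarrow[A_1]$.

Next consider a sequence of cells with $\delta j\to\sigma\in(0,\sigma_1)$, in one of two situations:

- (i) $p<q$, $(f,\lambda,r)=(\bar F,\nu,r_1)$, and $k-j$ is constant;
- (ii) $(f,\lambda,r)=(\bar G,1/p,r_2)$, $k\le k_0$, and $k-j\to\infty$.

We claim that if $f\rightsquigarrow\mathfrak n$, where $\mathfrak n$ is the corresponding measure in (3.9), then
$$\|\mathcal T_\lambda f-\Pi_\lambda\mathfrak n_\sigma\|_{r;jk}\to0.\tag{6.9}$$
In case (ii), $\Pi_\lambda\mathfrak n_\sigma$ is evaluated at $\omega\in\mathbb S$.

To prove the claim we make three approximations.

1. Convolve $\mathcal T_\lambda f$ with a mollifier supported in $[0,\eta]$. By the bound on $\partial_\tau\mathcal T_\lambda f$ in (6.8), the error is $O(\eta)$.
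2. Multiply $f$ by a continuous cutoff equal to $1$ for $|z'-j|\le L$ and to $0$ for $|z'-j|\ge2L$. By Lemma 6 and (6.8), the error is $O(e^{-cL})+o(1)$. In case (ii) this uses $\mu_2<1/p$.
3. In case (i), remove the region $s'\le2L+2$ by a continuous cutoff equal to $1$ for $s'\ge2L+3$. Since $\bar F=O(\delta)$ on the part removed, Lemma 6 bounds the error by $o(1)$.

For small $\varepsilon$, the kernel is now bounded on the support of the source, by Lemma 5(b). Fix $(y-j,z-k,\omega)$. The kernel converges locally uniformly away from the diagonal, and the limit measure does not charge the diagonal. So the truncated integrals converge, pointwise and boundedly, to the corresponding integrals against $dz'\,d\mathfrak n_\sigma$.

As $L\to\infty$, these limits tend boundedly to $\Pi_\lambda\mathfrak n_\sigma$, by Lemma 5(a). Finally let $\eta\to0$. This proves (6.9).

For $p<q$, case (i) shows that $\varepsilon^{1-p}U_0+\mathcal U\bar w\to\Pi_\nu[A(\sigma)]$ in $L^{r_1}$ on cells with $k-j$ fixed. These functions are bounded in $L^{\hat r_1}$ and $\hat r_1>q$, so the convergence also holds in $L^q$. Moreover, when $\delta k\to\sigma>0$, (6.8) gives
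$$\|\bar G\|_{1;jk}\le Ce^{-(1-q\mu_1)(k-j)}.$$
By (3.9), therefore, $\bar G\rightsquigarrow\langle A\rangle$.

Now apply case (ii) and (3.9), using symmetry for the other component when $p=q$. For each $\eta>0$ we obtain
$$\delta^{-1/p}\|\mathcal N\bar w-\bar w\|_{r_2;jk}\to0,$$
uniformly over $k\le k_0$, $\delta j\ge\eta$ and $\delta(k-j)\ge\eta$. For each $k$ there are $O(1/\delta)$ such cells, so they contribute $o(1)$ to the $X_k$ norm. By (6.8), the remaining cells contribute at most $C\eta^{1/p}+o(1)$. Let $\eta\to0$. ∎

### Conclusion

By (6.8) we can fix $M\ge1$, independent of $\beta$ and $\varepsilon$, such that $\bar w$ is $(M-1)$-bounded and $\|\bar w^\sharp\|\le M$. Then fix $\beta$ so that the factor in Lemma 7 is at most $1/2$ for small $\varepsilon$. The set
$$\mathcal C=\{w:\ \|w^\sharp\|\le M,\ \|w-\bar w\|\le\eta\}$$
is complete for $\|\cdot\|$, by weak lower semicontinuity.

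Since $E_k\le e^{\beta\sigma_0}$, (6.2) gives $\|w-\bar w\|_{\hat X_k}\le C\eta^\vartheta$ on $\mathcal C$. Then (6.7) and (6.2) give $\|\mathcal Uw-\mathcal U\bar w\|_{\hat Y_k}\le C\eta^\vartheta$. So for a small $\eta$, independent of $\varepsilon$, every $w\in\mathcal C$ is $M$-bounded. By Lemmas 7 and 8,
$$\|(\mathcal Nw)^\sharp\|\le\tfrac12(1+M)\le M,\qquad\|\mathcal Nw-\bar w\|\le\tfrac\eta2+o(1).$$
Thus $\mathcal N$ is a contraction of $\mathcal C$ for small $\varepsilon$.

Its fixed point gives a weak solution for $t_0\le t<e^{k_0}/2$. This solution lies in $H^1_{\rm loc}\subset L^{2(n+1)/(n-1)}_{\rm loc}$. Also $|u|^{q-1},|v|^{p-1}\in L^{1/\varpi}_{\rm loc}\subset L^{(n+1)/2}_{\rm loc}$. So it is the strong solution, and
$$\liminf\delta\log T(\varepsilon)\ge\sigma_0 .$$

On each fixed time interval, the bounds above give $u=O(\varepsilon)$ in $L^{\hat r_1}$ and $v=O(\varepsilon)$ in $L^{\hat r_2}$. Since $\hat r_1>q$ and $\hat r_2>p$, condition (1.3) holds. Theorem 1(a) then gives
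$$\limsup\delta\log T(\varepsilon)\le\sigma_*.$$
As $\sigma_0<\sigma_*$ was arbitrary, Theorem 2 follows. ∎
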